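# Finite jet determination of smooth CR mappings at minimal points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the smooth CR diffeomorphisms of a smooth real hypersurface in $\mathbb C^N$ are determined by a finite jet at every point where the hypersurface is minimal and holomorphically nondegenerate. Neither hypothesis can be omitted. At points of finite type the result holds in every codimension with an explicit jet order, and in $\mathbb C^2$ the order is 2. The main step is a unique continuation theorem for CR functions that satisfy a degenerate reflection identity.

## 0. Introduction

By H. Cartan's uniqueness theorem, two automorphisms of a bounded domain which agree to first order at an interior point are equal. At a boundary point, the analogous question leads to a local problem about the CR diffeomorphisms of a real hypersurface. Where the Levi form is nondegenerate, the theory of Chern and Moser [CM] shows that 2-jets determine such mappings. Ebenfelt [E, Theorem 1] proved that $2k_0$-jets do so at a $k_0$-nondegenerate point of a smooth hypersurface. He also bounded the dimension of the space of infinitesimal CR automorphisms under two much weaker hypotheses, minimality and holomorphic nondegeneracy. We show here that these weaker hypotheses already imply finite jet determination.

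Throughout, smooth means $C^\infty$, and a function is *flat* at $p$ if its Taylor series there is zero. Let $M\subset\mathbb C^N$ be a smooth generic submanifold of codimension $d\ge1$ and CR dimension $n=N-d\ge 1$. Let $\bar L_1,\dots,\bar L_n$ be a local basis of its CR vector fields. We use the following standard notions (see [BER1]).

- $M$ is *minimal* at $p$ if it contains no CR submanifold through $p$ of smaller dimension and the same CR dimension.
- $M$ is of *finite type* at $p$ if the $L_j$, the $\bar L_j$ and their iterated commutators span $\mathbb CT_pM$. This implies minimality. The converse fails for smooth $M$.
- $M$ is *holomorphically nondegenerate* at $p$ if no nonzero vector field $\sum Y_j\partial_{Z_j}$ with $Y_j\in\mathbb C[[Z-p]]$ is formally tangent to $M$.

To measure nondegeneracy, let $M'\subset\mathbb C^{N'}$ be a smooth real submanifold with defining functions $\rho'_1,\dots,\rho'_{d'}$, and let $f\colon M\to M'$ be a smooth CR mapping. Consider the $\mathbb C^{N'}$-valued functions
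$$\bar L^\alpha\big((\rho_i')_{Z'}\circ f\big),\qquad |\alpha|\le \ell,\quad 1\le i\le d'. \tag{0.1}$$
Let $\nu_\ell\le\infty$ be the least vanishing order at $p$ of a determinant formed from $N'$ of them, and put
$$\kappa(f,p)=\min_{\ell\geq 0}\,(\ell+\nu_\ell),\qquad \kappa(M,p)=\kappa(\mathrm{id}_M,p).\tag{0.2}$$
These numbers do not depend on the basis or the defining functions, since the module spanned by (0.1) does not. They are upper semicontinuous in $p$. The number $\kappa(M,p)$ is finite exactly when $M$ is holomorphically nondegenerate at $p$ (Lemma 1.1).

**Theorem 1.** *Let $M,M'\subset\mathbb C^N$ be smooth real hypersurfaces, with $M$ minimal and holomorphically nondegenerate at $p$. There is an integer $k$, depending only on the germ $(M,p)$, such that two germs at $p$ of smooth CR diffeomorphisms $M\to M'$ with the same $k$-jet coincide.*

*If $M$ is of finite type at $p$, one can take $k=2\kappa(M,p)$. If $N=2$ and $M$ is of finite type at $p$, then holomorphic nondegeneracy is automatic and one can take $k=2$.*

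At a $k_0$-nondegenerate point, $M$ is of finite type and $\kappa(M,p)\le k_0$. So Theorem 1 contains [E, Theorem 1], with the same jet order. Examples in §4.1 show that minimality cannot be dropped, and that holomorphic nondegeneracy at $p$ cannot be replaced by Levi nondegeneracy on a dense set.

Work on this problem since [E] falls into two groups; see the survey [LM3]. The first concerns real-analytic or formal mappings. Baouendi, Mir and Rothschild [BMR] treated holomorphically nondegenerate manifolds of finite type; see also [BER2], [J], [LM1]. Hypersurfaces of infinite type were treated in [ELZ], [LM2], [JL]. For smooth manifolds and mappings, such results show only that a finite jet determines the Taylor series.

The second group determines the smooth mapping itself. Complete differential systems give this under finite nondegeneracy assumptions [E], [EL], [KZ], and Tumanov [T2] treated Levi nondegenerate manifolds of any codimension. Stationary discs give sharp orders for certain Levi nondegenerate manifolds (see [BM]). They also reach some finite type hypersurfaces that are not finitely nondegenerate. The closest results to ours are those of Bertrand and Della Sala [BD] in $\mathbb C^2$, and of Bertrand, Della Sala and Lamel [BDL] for allowable perturbations of suitable generically Levi nondegenerate polynomial models. The disc method needs only finitely many derivatives, a refinement we do not pursue. Theorem 1 makes no assumption on a model, on the Levi rank, or on the type.

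The passage from the Taylor series to the mapping is supplied by the next result.

**Theorem 2.** *Let $M\subset\mathbb C^N$ be a smooth generic submanifold, minimal at $p$. Let $a$ be a germ at $p$ of a smooth CR mapping into $\mathbb C^{N'}$ such that*
$$\Delta\, a=P\,\bar a. \tag{0.3}$$
*Here $P$ is a matrix of linear differential operators on $M$ with smooth coefficients, and $\Delta$ is a smooth function which is not flat at $p$. If $a$ is flat at $p$, then $a=0$.*

The proof reflects $a$ across $M$ by almost holomorphic extension and uses singular power weights. This idea comes from boundary unique continuation for curves attached to totally real submanifolds, as in Alinhac, Baouendi and Rothschild [ABR]. The new difficulties are that $\Delta$ vanishes and that $P$ loses derivatives in every direction.

Theorem 2 applies in all codimensions and to noninvertible mappings. Call $M$ *weakly of finite type* at $p$ if some determinant formed from $\dim M$ of the fields $L_j$, $\bar L_j$ and their iterated commutators is not flat at $p$.

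**Theorem 3.** *Let $M\subset\mathbb C^N$ be a smooth generic submanifold of codimension $d$, minimal at $p$. Let $f,g\colon (M,p)\to M'$ be germs of smooth CR mappings into a smooth real submanifold $M'\subset\mathbb C^{N'}$, with $\kappa(f,p)<\infty$.*

*(a) If $g-f$ is flat at $p$, then $g=f$.*

*(b) If $M$ is of finite type at $p$ and $j^k_pg=j^k_pf$ for $k=(d+1)\kappa(f,p)$, then $g=f$.*

*(c) If $M$ is weakly of finite type at $p$, there is an integer $k$, independent of $g$, such that $j^k_pg=j^k_pf$ implies $g=f$.*

In particular, the smooth CR diffeomorphisms of a holomorphically nondegenerate generic submanifold of finite type are determined by their jets of order $(d+1)\kappa(M,p)$.

We end with two applications.

**Theorem 4.** *(a) Let $\Omega\subset\mathbb C^N$, $N\ge2$, be a bounded pseudoconvex domain with smooth boundary of finite D'Angelo type. There is an integer $k$, equal to 2 if $N=2$, with the following property. If $f$ is an automorphism of $\Omega$ and $f(Z)=Z+o(|Z-p|^k)$ at some $p\in\partial\Omega$, then $f$ is the identity.*

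*(b) Let $M\subset\mathbb C^N$ be a connected real-analytic generic submanifold which is holomorphically nondegenerate and minimal at some point. Then for every $p\in M$, minimal or not, there is an integer $k$ such that germs at $p$ of biholomorphisms preserving $M$ are determined by their $k$-jets.*

For real-analytic boundaries, (a) is contained in [LM1] and [ELZ]. Related global rigidity theorems are proved in [Z]. For hypersurfaces, (b) is known [ELZ], [LM2], [JL]. We know of no earlier proof of (b) at nonminimal points in higher codimension.

## 1. Preliminaries

Take $p=0$ and coordinates $Z=(z,w)\in\mathbb C^n\times\mathbb C^d$ in which $M$ is defined by
$$\rho:=\operatorname{Im}w-\phi(z,\operatorname{Re}w)=0,\qquad \phi(0)=0,\quad d\phi(0)=0.$$
We use $x=(\operatorname{Re}z,\operatorname{Im}z,\operatorname{Re}w)\in\mathbb R^s$, $s=2n+d$, as coordinates on $M$. We normalize the $L_j$ by $L_jz_k=\delta_{jk}$, so that they commute.

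Let $R=\mathbb C[[x]]$, and let $\mathbb K$ be its field of fractions. In formal arguments we identify smooth functions on $M$ with their Taylor series. We write $\operatorname{ord}$ for the vanishing order at $0$, taking the minimum over the components of a vector. Conjugation of power series acts on the coefficients. The Taylor series of a smooth CR function $a$ equals $\hat a(Z(x))$ for a unique $\hat a\in\mathbb C[[Z]]$; see [BER1, Proposition 1.7.14].

The first assertion of the next lemma is the formal version of Stanton's criterion.

**Lemma 1.1.** *$M$ is holomorphically nondegenerate at $0$ if and only if $\kappa(M,0)<\infty$. In that case $\kappa(f,0)<\infty$ for every smooth CR mapping $f$ into a generic submanifold $M'\subset\mathbb C^N$ of codimension $d$ such that $\det\hat f_Z\neq0$ in $\mathbb C[[Z]]$.*

*Proof.* Write $(\chi,\tau)$ for the variables $(\bar z,\bar w)$. The Taylor series of $\rho$ generates the same ideal as $\tau-\Theta(Z,\chi)$, for some series $\Theta$. Then $R=\mathbb C[[Z,\chi]]$ and $\bar L_j=\partial_{\chi_j}$. So $\kappa(M,0)=\infty$ means that the rows of all the matrices $\partial_\chi^\alpha\Theta_Z$ have rank less than $N$ over $\mathbb K$.

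If this holds, set $\chi=0$. We obtain a nonzero $Y=\sum Y_j(Z)\partial_{Z_j}$ which annihilates every $\partial_\chi^\alpha\Theta(Z,0)$. Thus $Y\Theta=0$, and $Y$ is tangent to $M$. Conversely, a tangent field $Y$ satisfies $Y\Theta=0$, so its coefficient vector is in the kernel of all these matrices.

For the second assertion, the chain rule gives $(\rho'_{Z'}\circ f)\hat f_Z=U\rho_Z$ with a $d\times d$ matrix $U$ over $R$. The left side has rank $d$, so $U$ is invertible over $\mathbb K$. Also $\bar L_j\hat f_Z=0$. Hence the vectors (0.1), taken for all $\ell$, have the same rank over $\mathbb K$ for $f$ as for the identity. ∎

**Lemma 1.2.** *A hypersurface which is holomorphically nondegenerate at $0$ is weakly of finite type there. A hypersurface in $\mathbb C^2$ of finite type at $0$ is holomorphically nondegenerate there.*

*Proof.* Differentiating $\langle\rho_Z,L_k\rangle=0$ gives
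$$\langle \bar L_j\rho_Z,L_k\rangle=-\langle\partial\rho,[\bar L_j,L_k]\rangle .$$
So the Levi form is flat if and only if $\bar L_j\rho_Z\in R\rho_Z$ for all $j$. In that case all $\bar L^\alpha\rho_Z$ lie in $R\rho_Z$, and $\kappa(M,0)=\infty$. A Levi form that is not flat gives weak finite type, which proves the first claim.

At a point of finite type the Levi form is not flat, since otherwise all commutators would lie in the $R$-span of the $L_j$ and $\bar L_j$. If $N=2$, it follows that $\det(\rho_Z,\bar L_1\rho_Z)$ is not flat. ∎

We shall use three known theorems.

**(A) Wedge extension** ([T1]; see [BER1, §7.5 and Chapter VIII]). Let $M$ be minimal at $0$, and let $a$ be a germ of a smooth CR mapping into $\mathbb C^{N'}$. Then $a$ extends holomorphically to a connected wedge $W=\{Z\in U:\rho(Z)\in\Gamma\}$. Here $U$ is a neighborhood of $0$ and $\Gamma\subset\mathbb R^d\setminus\{0\}$ is a nonempty open convex cone. All derivatives $\partial^\beta a$ of the extension are continuous on $W\cup(M\cap U)$.

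**(B) The Segre mappings** ([BER2]). Put $v^0=0$. Let $v^j(t^1,\dots,t^j)$, with $t^i\in\mathbb C^n$, be the formal mapping into $\mathbb C^N$ whose $z$-component is $t^j$ and which satisfies $\rho(v^j,\bar v^{j-1})=0$ formally. If $M$ is of finite type at $0$, then $v^{d+1}$ has generic rank $N$. In particular, $h\circ v^{d+1}=0$ implies $h=0$ for $h\in\mathbb C[[Z]]$.

**(C) Gabber's theorem** ([G, Theorem I]). Let $\mathcal D$ be a filtered ring such that $\operatorname{gr}\mathcal D$ is a commutative Noetherian $\mathbb Q$-algebra. Let $E$ be a finitely generated $\mathcal D$-module. The radical $\mathcal J(E)$ of the annihilator of $\operatorname{gr}E$ is the same for all good filtrations of $E$, and it is closed under the Poisson bracket.

## 2. A reflection identity for pairs of CR mappings

In this section $M$ need not be minimal. Fix $f\colon(M,0)\to M'$ with $\kappa(f,0)<\infty$. Choose $\ell$ and a determinant $\Delta_0$ of vectors (0.1) so that $\nu=\operatorname{ord}\Delta_0$ satisfies $\ell+\nu=\kappa(f,0)$. Let $g\colon (M,0)\to M'$ be another smooth CR mapping. Put $a=g-f$ and $\mu=\operatorname{ord}a$, and assume $\mu>\ell+\nu$.

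**Lemma 2.1.** *There are a smooth function $\Delta$ with $\operatorname{ord}\Delta=\nu$ and a matrix $P$ of differential operators of order at most $\ell$ such that*
$$\Delta a=P\bar a.\tag{2.2}$$
*There is also a matrix $P_0$ of such operators, independent of $g$, for which*
$$\operatorname{ord}(\Delta_0a-P_0\bar a)\ge 2\mu-2\ell.\tag{2.3}$$

*Proof.* Define the row vectors $\lambda_i=\int_0^1(\rho_i')_{Z'}(f+ta)\,dt$. Since $\rho_i'(g)=\rho_i'(f)=0$, we have $\lambda_ia+\bar\lambda_i\bar a=0$. Since $a$ is CR,
$$(\bar L^\alpha\lambda_i)\,a=-\bar L^\alpha(\bar\lambda_i\bar a).$$
Take the $N'$ pairs $(\alpha,i)$ that define $\Delta_0$ and apply Cramer's rule. This gives (2.2), with $\Delta=\det(\bar L^\alpha\lambda_i)$.

The same formulas, with $(\rho'_i)_{Z'}\circ f$ in place of $\lambda_i$, define $\Delta_0$ and $P_0$. These two vectors differ by a function of order at least $\mu$. Hence $\Delta-\Delta_0$ and the coefficients of $P-P_0$ have order at least $\mu-\ell>\nu$. Both remaining claims follow. ∎

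The next proof is the Segre set argument of [BER2] and [BMR], arranged so that the jet order is explicit.

**Proposition 2.4.** *If $M$ is of finite type at $0$ and $\mu>(d+1)(\ell+\nu)$, then $a$ is flat.*

*Proof.* Let $t=(t^1,\dots,t^{d+1})$. Define $\mathbb C[[t]]$-algebra automorphisms of $\mathbb C[[x,t]]$ by
$$T_0=\mathrm{id},\qquad T_j=\bar T_{j-1}\circ \exp(t^j\cdot L),\qquad\text{where } \bar T h:=\overline{T\bar h}.$$
For $h\in R$, let $\omega_j(h)$ be the order of $T_jh$ in the variables $x$. It has three properties.

1. We have $\omega_j(hh')=\omega_j(h)+\omega_j(h')$. Setting $t=0$ shows that $\omega_j(h)\le\operatorname{ord}h$.
2. For a formal vector field $X$, we have $\omega_j(Xh)\ge\omega_j(h)-1$. Indeed, $T_jXT_j^{-1}$ is a derivation, so it maps the ideal $(x)^q$ into $(x)^{q-1}$.
3. If $h$ is CR, then $L_k\bar h=0$ for all $k$. Thus $T_j\bar h=\overline{T_{j-1}h}$, and $\omega_j(\bar h)=\omega_{j-1}(h)$.

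Applying these to (2.2) gives
$$\nu+\omega_j(a)\ge\omega_j(P\bar a)\ge\omega_{j-1}(a)-\ell.\tag{2.5}$$
Since $\omega_0(a)=\mu$, we get $\omega_{d+1}(a)\ge1$. This says that $\hat a\circ u^{d+1}=0$, where $u^j=(T_jZ)|_{x=0}$.

By the identity in property 3, $\rho(u^j,\bar u^{j-1})=0$. The $z$-component of $u^j$ is $t^j+t^{j-2}+\cdots$. Hence $u^{d+1}$ is $v^{d+1}$ composed with an invertible linear change of $t$. By (B), $\hat a=0$. ∎

At points of infinite type the Segre mappings do not have full rank, and we use (C) instead.

**Proposition 2.6.** *If $M$ is weakly of finite type at $0$, there is an integer $k$, independent of $g$, such that $\mu>k$ implies that $a$ is flat.*

*Proof.* Let $\mathcal D$ be the ring of differential operators in $x$ with coefficients in $\mathbb K$, filtered by order. Then $\operatorname{gr}\mathcal D=\mathbb K[\xi_1,\dots,\xi_s]$. Let $E$ be the left $\mathcal D$-module with generators $\mathbf a=(\mathbf a_1,\dots,\mathbf a_{N'})$ and $\mathbf b=(\mathbf b_1,\dots,\mathbf b_{N'})$ and relations
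$$\bar L_j\mathbf a=0,\qquad L_j\mathbf b=0,\qquad \Delta_0\mathbf a=P_0\mathbf b,\qquad \bar\Delta_0\mathbf b=\bar P_0\mathbf a.\tag{2.7}$$

Since $\Delta_0$ is invertible in $\mathbb K$, the $\mathbf a_i$ alone generate $E$. For the good filtration that they define, the symbol of $\bar L_j$ annihilates the generators of $\operatorname{gr}E$. It therefore lies in $\mathcal J(E)$. The $\mathbf b_i$ also generate $E$, so the symbol of $L_j$ lies in $\mathcal J(E)$ too.

By (C), $\mathcal J(E)$ contains the symbols of all iterated commutators. By hypothesis, these symbols span the linear forms in $\xi$ over $\mathbb K$. Thus a power of the ideal $(\xi)$ annihilates $\operatorname{gr}E$, and $\dim_{\mathbb K}E<\infty$.

Let $\mathcal E=\sum x_j\partial_{x_j}$. For each $i$ there is a finite relation $\sum_jp_{ij}\mathcal E^j\mathbf a_i=0$ in $E$, with $p_{ij}\in\mathbb K$ not all zero. In the free module, its left side is a $\mathcal D$-linear combination of the relations (2.7). After clearing denominators, we may assume that the $p_{ij}$ and the coefficients of all operators in this combination lie in $R$.

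Now substitute $a$ for $\mathbf a$ and $\bar a$ for $\mathbf b$. The first two groups of relations hold exactly, and the last two hold with the error (2.3). Hence
$$\operatorname{ord}\sum_jp_{ij}\,\mathcal E^ja_i\ \ge\ 2\mu-C,\tag{2.8}$$
where $C$ and the $p_{ij}$ do not depend on $g$.

Put $q_i=\min_j\operatorname{ord}p_{ij}$, and let $p_{ij}^0$ be the homogeneous part of $p_{ij}$ of degree $q_i$. Suppose $\mu<\infty$. Choose $i$ with $\operatorname{ord}a_i=\mu$, and let $a_i^0$ be the leading homogeneous part of $a_i$. The part of degree $\mu+q_i$ of the sum in (2.8) is
$$\Big(\sum_jp^0_{ij}(x)\,\mu^j\Big)a_i^0(x).$$
The first factor vanishes identically in $x$ for only finitely many values of $\mu$. For every other value, (2.8) gives $\mu\le C+q_i$. So the finite values of $\mu$ are bounded independently of $g$. ∎

## 3. Proofs of Theorems 1–4

We first prove Theorem 2. Take $p=0$ and extend $a$ to the wedge $W$ given by (A). If $P$ has order $\ell$, the chain rule turns (0.3) into
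$$\Delta a=\sum_{|\beta|\le\ell}b_\beta\,\overline{\partial^\beta a}\qquad\text{on }M,\tag{3.1}$$
with smooth matrices $b_\beta$. Since $a$ is flat on the generic manifold $M$, we have $\partial^\beta a(0)=0$ for all $\beta$. Put
$$\nu=\operatorname{ord}\Delta,\qquad m=\ell+1,\qquad K=\nu+4m.$$
For a smooth function $\psi$ of one or several real variables, set
$$\tilde\psi(x+iy)=\sum_{|\alpha|\le K}\partial^\alpha\psi(x)\frac{(iy)^\alpha}{\alpha!}.\qquad\text{Then }\ \bar\partial\tilde\psi=O(|y|^K).\tag{3.2}$$

Let $\Phi(x)\in\mathbb C^N$ be the point of $M$ with coordinates $x$. Choose $e=(e',e'')\in\mathbb R^{2n}\times\Gamma$ at which the homogeneous part of $\Delta$ of degree $\nu$ is nonzero. For $v=(v_1,v_2)\in\mathbb R^s\times\mathbb R^s$ and $\zeta\in\mathbb C$, define
$$A_v(\zeta)=\tilde\Phi(\zeta v_1+\zeta^2v_2).$$
We also put
$$V_\theta=\{v:|v_1-e|\le\theta,\ |v_2|\le\theta\},\qquad D^+=\{|\zeta|\le r,\ \operatorname{Im}\zeta\ge0\}.$$

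**Lemma 3.3.** *There are $\sigma,r\in(0,1/2)$ and $c,C>0$ such that the following hold for $v\in V_{2\sigma}$ and $\zeta\in D^+$.*

*(i) $A_v(\zeta)\in M$ if $\zeta$ is real, and $A_v(\zeta)\in W$ otherwise. Moreover, $|\bar\partial A_v(\zeta)|\le C(\operatorname{Im}\zeta)^K$.*

*(ii) For real $t\in[-r,r]$, we have $\Delta(A_v(t))=t^\nu\delta_v(t)$, where $\delta_v(t)$ is smooth in $(v,t)$ and nowhere zero.*

*(iii) Let $0\le\theta<\theta+\tau\le2\sigma$, $v\in V_\theta$ and $\operatorname{Im}\zeta>0$. Then $\{A_{v'}(\zeta):v'\in V_{\theta+\tau}\}$ contains the ball in $\mathbb C^N$ with center $A_v(\zeta)$ and radius $c\tau(\operatorname{Im}\zeta)^2$.*

*Proof.* The function $\rho\circ\tilde\Phi$ vanishes for $y=0$. Its differential at the origin sends $x+iy$ to $y''$, the last $d$ components of $y$. Hence
$$\rho(\tilde\Phi(x+iy))=y''+O\big(|y|(|x|+|y|)\big).$$
Also $\operatorname{Im}(\zeta v_1+\zeta^2v_2)=(\operatorname{Im}\zeta)(v_1+2v_2\operatorname{Re}\zeta)$. It follows that
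$$\rho(A_v(\zeta))=(\operatorname{Im}\zeta)\big(e''+O(\sigma+r)\big).$$
Together with (3.2), this proves (i) for small $\sigma$ and $r$. Statement (ii) follows from the choice of $e$.

Because $M$ is generic, $\tilde\Phi\colon\mathbb C^s\to\mathbb C^N$ is a submersion near $0$. So it maps each small ball near $0$ onto a set containing a ball of comparable radius about the image of the center. For $\eta\in\mathbb C^s$, the equation $\zeta h_1+\zeta^2h_2=\eta$ has the real solution
$$h_2=\frac{\operatorname{Im}(\eta/\zeta)}{\operatorname{Im}\zeta},\qquad h_1=\operatorname{Re}(\eta/\zeta)-h_2\operatorname{Re}\zeta .$$
It satisfies $|h_1|,|h_2|\le2|\eta|(\operatorname{Im}\zeta)^{-2}$. This proves (iii). ∎

For $0\le\theta\le2\sigma$ and integers $j\ge0$, put
$$u_\theta(\zeta)=\max_{v\in V_\theta}|a(A_v(\zeta))|,\qquad S_j(\theta)=\sup_{\zeta\in D^+\setminus\{0\}}|\zeta|^{-2mj}u_\theta(\zeta).$$
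These are finite because $a$ is flat. By Lemma 3.3(iii) and Cauchy's estimates,
$$|\partial^\beta a(A_v(\zeta))|\le C\tau^{-m}(\operatorname{Im}\zeta)^{-2m}\,u_{\theta+\tau}(\zeta),\qquad |\beta|\le m,\quad v\in V_\theta.\tag{3.4}$$
The same value of $\zeta$ occurs on both sides of (3.4). Consequently, inserting a high power of $\zeta$ as a weight does not change the constant.

**Lemma 3.5.** *There is a constant $C$ such that, for all $j\ge1$ and $0\le\theta<\theta+\tau\le2\sigma$,*
$$S_j(\theta)\le Cr^{-2mj}+C\tau^{-m}S_{j-1}(\theta+\tau).\tag{3.6}$$

*Proof.* Fix $v\in V_\theta$. For real $t$, put $B_\beta(t)=b_\beta(A_v(t))/\delta_v(t)$. On the disc $|\zeta|\le r$, define
$$G(\zeta)=\begin{cases}\zeta^\nu\, a(A_v(\zeta)),&\operatorname{Im}\zeta\ge0,\\[3pt] \displaystyle\sum_{|\beta|\le\ell}\tilde B_\beta(\zeta)\,\overline{(\partial^\beta a)(A_v(\bar\zeta))},&\operatorname{Im}\zeta\le0.\end{cases}$$
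By (3.1), the two definitions agree on the real axis. Each is smooth on its closed half-disc and flat at $0$. The function $G$ is bounded uniformly in $v$.

Let $\zeta^+=\operatorname{Re}\zeta+i|\operatorname{Im}\zeta|$. Since $a$ is holomorphic in $W$, every term of $\bar\partial G$ contains a factor $\bar\partial A_v$, its conjugate, or $\bar\partial\tilde B_\beta$. Using (3.2), Lemma 3.3(i) and (3.4), we obtain off the real axis
$$|\bar\partial G(\zeta)|\le C|\operatorname{Im}\zeta|^K\max_{|\beta|\le m}|\partial^\beta a(A_v(\zeta^+))|\le C\tau^{-m}|\zeta|^{\nu+2m}u_{\theta+\tau}(\zeta^+).$$

The function $F=\zeta^{-\nu-2mj}G$ is continuous on the disc and smooth on each closed half-disc. So its distributional $\bar\partial$ is the pointwise one, and
$$|\bar\partial F|\le C\tau^{-m}S_{j-1}(\theta+\tau).$$
The Cauchy transform of $\bar\partial F$ over the disc is bounded by $2r\sup|\bar\partial F|$, and it differs from $F$ by a holomorphic function. The maximum principle therefore gives
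$$\sup|F|\le\sup_{|\zeta|=r}|F|+4r\sup|\bar\partial F|.$$
On $D^+$ we have $|F|=|\zeta|^{-2mj}|a\circ A_v|$. All constants are uniform in $v$, so (3.6) follows. ∎

*Proof of Theorem 2.* Fix an integer $J\ge1$. Apply (3.6) $J$ times with $\tau=\sigma/J$, starting from $\theta=\sigma$. This gives
$$S_J(\sigma)\le C\sum_{i=0}^{J-1}(C\tau^{-m})^i\,r^{-2m(J-i)}+(C\tau^{-m})^JS_0(2\sigma)\le(C_1J)^{mJ},$$
with $C_1$ independent of $J$. Hence $u_\sigma(\zeta)\le(C_1J|\zeta|^2)^{mJ}$ for every $J\geq1$. For small $\zeta$, take $J$ to be the integer part of $(2C_1|\zeta|^2)^{-1}$. We obtain
$$u_\sigma(\zeta)\le C\exp(-c_1|\zeta|^{-2}),\qquad c_1>0.\tag{3.7}$$

Let $\gamma$ be the second order Taylor polynomial at $0$ of $t\mapsto\Phi(te)$. Then $\gamma(\zeta)=A_{(e,0)}(\zeta)+O(|\zeta|^3)$. On the sector $\Sigma=\{|\arg\zeta-\pi/2|<\pi/3\}$ we have $\operatorname{Im}\zeta\ge|\zeta|/2$. Apply Lemma 3.3(iii) with $\theta=0$ and $\tau=\sigma$. For small $\zeta\in\Sigma$, it shows that the ball with center $\gamma(\zeta)$ and radius $|\zeta|^3$ lies in $W$, and that $|a|\le u_\sigma(\zeta)$ on this ball.

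By (3.7) and Cauchy's estimates, each function $(\partial^\beta a)\circ\gamma$ is holomorphic in $\Sigma$ near $0$ and is $O(\exp(-c_1|\zeta|^{-2}/2))$. In the variable $\omega=(i/\zeta)^{3/2}$, it becomes a bounded holomorphic function on a half-plane $\operatorname{Re}\omega>\omega_0$ which is $O(\exp(-c_1|\omega|^{4/3}/2))$. Such a function is zero, by the Phragmén–Lindelöf principle.

Thus all derivatives of $a$ vanish at a point of the connected set $W$. So $a=0$ in $W$, and hence on $M$ near $0$. ∎

*Proof of Theorem 3.* If $a=g-f$ is flat, Lemma 2.1 gives an identity (0.3) with $\Delta$ not flat. Theorem 2 then proves (a). Part (b) follows from (a) and Proposition 2.4. Part (c) follows from (a) and Proposition 2.6. ∎

*Proof of Theorem 1.* Replacing the pair $(f,g)$ by $(\mathrm{id},f^{-1}\circ g)$, we may assume that $M'=M$ and $f=\mathrm{id}$. By Lemmas 1.1 and 1.2, $\kappa(M,p)<\infty$ and $M$ is weakly of finite type at $p$. The first assertion now follows from Theorem 3(c), and the order $2\kappa(M,p)$ from Theorem 3(b).

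Let $N=2$, and let $M$ be of type $q<\infty$ at $p=0$. It is holomorphically nondegenerate by Lemma 1.2. Give $z$ the weight 1 and $w$ the weight $q$. In suitable coordinates,
$$\rho=\rho_0+(\text{terms of weight}>q),\qquad \rho_0=\operatorname{Im}w-H(z,\bar z),$$
where $H$ is a homogeneous polynomial of degree $q$ which is not harmonic.

Suppose that $g$ has the 2-jet of the identity. Pullback by $\hat g$ and its conjugate is an automorphism of $\mathbb C[[Z,\bar Z]]$. It preserves the ideal $(\rho)$ and is unipotent modulo each power of the maximal ideal. Its logarithm is therefore a derivation $Y+\bar Y$ preserving $(\rho)$, where $Y$ is a formal holomorphic vector field with zero 2-jet.

Suppose $Y\ne0$, and let $Y_0$ be its weighted homogeneous part of lowest weight. Comparing terms of lowest weight shows that $\rho_0$ divides $(Y_0+\bar Y_0)\rho_0$. So the flow of the polynomial field $Y_0+\bar Y_0$ consists of local biholomorphisms which preserve $\{\rho_0=0\}$ and have the 2-jet of the identity.

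By [ELZ], the local biholomorphisms of a real-analytic hypersurface of finite type in $\mathbb C^2$ are determined by their 2-jets. Thus $Y_0=0$, a contradiction. Hence $\hat g=\mathrm{id}$, and $g=\mathrm{id}$ by Theorem 3(a). ∎

*Proof of Theorem 4.* (a) Automorphisms of $\Omega$ extend to diffeomorphisms of $\overline\Omega$, by [BL] and [C]. A hypersurface of finite D'Angelo type is of finite type and essentially finite, hence holomorphically nondegenerate (see [BER1], [LM1]). The function $\kappa(\partial\Omega,\cdot)$ is therefore finite and upper semicontinuous, so it is bounded. Take $k$ to be twice its maximum, or $k=2$ if $N=2$. By Theorem 1, $f$ is the identity on an open piece of $\partial\Omega$, and hence in $\Omega$.

(b) The manifold $M$ is holomorphically nondegenerate at every point, and it is of finite type off a proper real-analytic subset [BER1]. So near any $p$, some determinant of commutators is a nonzero real-analytic function. Thus $M$ is weakly of finite type at $p$. Apply Proposition 2.6, which does not require minimality, with $f=\mathrm{id}$. A holomorphic germ which is flat on $M$ is zero, and the result follows. ∎

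## 4. Concluding remarks

### 4.1. The hypotheses of Theorem 1

*Minimality cannot be omitted, even for real-analytic hypersurfaces.* The following example is in the spirit of the nonanalytic CR diffeomorphisms of Kossovskiy and Lamel [KL]. Let $\vartheta(z)$ be the real-analytic solution near $0$ of
$$\operatorname{Im}(ze^{-i\vartheta})=\vartheta,\qquad\vartheta(0)=0.$$
With $z=x+iy$, one finds $\vartheta=y-xy+x^2y-\tfrac12y^3+O(|z|^4)$, which is not harmonic. Let
$$M=\{\operatorname{Im}w=|w|^2\vartheta(z)\}\subset\mathbb C^2 .$$
For $w\ne0$ this equation reads $\operatorname{Im}(-1/w)=\vartheta(z)$. So $M$ is not Levi flat, and it is holomorphically nondegenerate at $0$.

Define $\psi=e^{-1/w}$ for $\operatorname{Re}w>0$ and $\psi=0$ otherwise. Since $\operatorname{Im}w=O(|w|^2)$ on $M$, this is a smooth CR function on $M$, flat at $0$. The product $\psi e^{-i\vartheta(z)}$ is real on $M$, so $\vartheta(z+\psi)=\vartheta(z)$ there. Hence $(z,w)\mapsto(z+\psi,w)$ is a nontrivial CR automorphism which agrees with the identity to infinite order at $0$.

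*Holomorphic nondegeneracy at $p$ cannot be replaced by nondegeneracy at nearby points.* Let $\psi(w)=\exp(-(w/i)^{-1/2})$ on the closed upper half-plane, and extend it smoothly to $\mathbb C$. Near $0\in\mathbb C^3$, consider
$$M=\Big\{\operatorname{Im}w=|z_1|^2+\big(\operatorname{Im}(z_2\overline{\psi(w)})\big)^2\Big\}.$$
This hypersurface is of finite type at $0$. Its part where $z_1\ne0$ is dense, connected and real-analytic, and it is strictly pseudoconvex where $z_2=0$. So $M$ is Levi nondegenerate on a dense open set. Nevertheless, $(z_1,z_2+\psi(w),w)$ is a nontrivial CR automorphism which agrees with the identity to infinite order at $0$.

### 4.2. The jet order and the remaining case

The order 2 in $\mathbb C^2$ is optimal, as the sphere shows. In higher dimensions the order must grow linearly with $\kappa$. To see this, take $\operatorname{Im}w=\operatorname{Re}(z_1\bar z_2^{\,q})$, as in an example of [LM1]. This hypersurface is of finite type and has $\kappa\le2q-1$ at $0$. Its automorphism $(z_1+iz_2^q,z_2,w)$ has the $(q-1)$-jet of the identity. We do not claim that the factor 2 in the bound $2\kappa$ is optimal for large $\kappa$, and we give no explicit order at minimal points of infinite type.

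One case is left open. Let $M$ have codimension at least 2, and suppose that it is minimal and holomorphically nondegenerate at $p$ but not weakly of finite type there. Theorem 3(a) shows that its CR diffeomorphisms are determined by their full Taylor series at $p$. We have not proved that a finite jet suffices. By Lemma 1.2, this case does not occur for hypersurfaces.
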